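\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}
\newcommand{\cP}{\mathcal P}\newcommand{\cO}{\mathcal O}\newcommand{\cM}{\mathcal M}
\newcommand{\Br}{\operatorname{Br}}\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cd}{\operatorname{codim}}

\begin{document}
\title[Weyl sums over arbitrary sets]{Mean value estimates for Weyl sums over arbitrary sets in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Weyl sum of degree $k$ in $d$ variables, with arbitrary coefficients, has square root cancellation (up to $N^\epsilon$ losses) at the critical exponent, once one hypersurface of degree less than $k$ is deleted. This gives Parsell--Vinogradov estimates for arbitrary sets of lattice points.
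\end{abstract}
\maketitle

\section{Introduction}

Fix $d\ge1$ and $k\ge2$. All constants may depend on $d$ and $k$. Let $\cP_j(R)$ denote the polynomials in $d$ variables of degree at most $j$ over a ring $R$, and let $n=\dim\cP_k(\R)$. The torus $\T=\cP_k(\R)/\cP_k(\Z)$ carries its Haar probability measure. Let $N\ge k$ and $[N]=\{1,\dots,N\}$. Given $a:[N]^d\to\C$ and $S\subset[N]^d$, write
$$f_S(\alpha)=\sum_{x\in S}a_xe(\alpha(x)),\qquad w(S)=\sum_{x\in S}|a_x|^2,$$
where $\alpha\in\T$ and $e(z)=e^{2\pi iz}$. Put
$$\rho_d=\binom{k+d}{d+1}.$$
The degrees of the monomials in $\cP_k$ add up to $d\rho_d$, so $2\rho_d$ is the critical exponent for these sums. We prove the following.

\begin{theorem}\label{main}
For each $a:[N]^d\to\C$ and each $\epsilon>0$,
$$\int_\T\ \min_{0\ne P\in\cP_{k-1}(\Z)}\Big|\sum_{x\in[N]^d,\ P(x)\neq0}a_xe(\alpha(x))\Big|^{2\rho_d}d\alpha\lesssim_\epsilon N^\epsilon\Big(\sum_x|a_x|^2\Big)^{\rho_d}.$$
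\end{theorem}

The exponent and the degree are both optimal. If $a\equiv1$, the minimum is $\gtrsim N^d$ on a set of measure $\gtrsim N^{-d\rho_d}$, which excludes exponents larger than $2\rho_d$. If $d\ge2$ and $a$ is the indicator function of $[N]^{d-1}\times[k-1]$, then all phases are small on a set of measure $\gtrsim N^{-(d-1)(\rho_d-1)}$. A hypersurface of degree $k-2$ misses $\gtrsim N^{d-1}$ points of this support, so $k-1$ cannot be lowered.

There is a version for each subvariety. Call $Z\subset[N]^d$ \emph{closed} if it is the zero set in $[N]^d$ of some $P\in\cP_{k-1}(\Z)$, possibly $P=0$. Intersections of closed sets are closed, as one sees by taking a generic linear combination. Thus each subset of $[N]^d$ has a closure. Define
$$h_Z(j)=\dim\big(\cP_j(\R)|_Z\big),\qquad \rk Z=h_Z(k-1),\qquad \rho(Z)=\sum_{j=0}^{k-1}h_Z(j).$$
Then $\rho([N]^d)=\rho_d$, and a proper closed subset of a closed set has smaller rank. For closed sets $Z_0\subsetneq Z_1$ and $S\subset Z_1\setminus Z_0$, define the broad part of $f_S$ by
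$$\Br_S^{Z_0,Z_1}(\alpha)=\min_{Z\text{ closed},\ Z_0\subset Z\subsetneq Z_1}|f_{S\setminus Z}(\alpha)|.$$
Let $\T(Z_0)\subset\T$ be the subtorus coming from the polynomials that vanish on $Z_0$, with its own Haar probability measure.

\begin{theorem}\label{rel}
Let $\rho=\rho(Z_1)-\rho(Z_0)$. For each $\epsilon>0$, uniformly in $Z_0,Z_1,S$ and $a$,
$$\int_{\T(Z_0)}\big(\Br_S^{Z_0,Z_1}\big)^{2\rho}\lesssim_\epsilon N^\epsilon w(S)^\rho.$$
\end{theorem}

Theorem \ref{main} is the case $Z_0=\emptyset$, $Z_1=[N]^d$.

\medskip
The mean values of $f_{[N]^d}$ with $a\equiv 1$ count solutions of the Parsell--Vinogradov system, see \cite{PPW}. Their order of growth was found in \cite{BDG} and \cite{Wo} for $d=1$, by Bourgain and Demeter \cite{BD} for $d=k=2$, in \cite{BDGuo} for $d=2$, $k=3$, and by Guo and Zhang \cite{GZ} in general; see also \cite{GZK}. Decoupling into cubes allows arbitrary coefficients, but it does not see the shape of their support. Because of coefficients supported on a line, it can give $\|f_S\|_q\lesssim N^\epsilon w(S)^{1/2}$ only for $q\le k(k+1)$, whatever the dimension. Theorem \ref{main} says that concentration on hypersurfaces of degree less than $k$ is the only obstruction all the way up to $q=2\rho_d$. For sets in general position, the range grows from $6$ to $8$ when $d=k=2$, and from $12$ to $30$ when $d=k=3$. The consequences are collected in the next section.

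The closest results of this type that we know concern small codimension. Guth, Maldague and Oh \cite{GMO} proved an $l^2$ decoupling for surfaces in $\R^3$ using overlapping flat boxes. Jing and Wu \cite{JW} showed that lines are the only obstruction to a near diagonal energy bound on algebraic surfaces in $\R^3$. Cushman, Demeter and Wu \cite{CDW} bounded the sixth moment for arbitrary points on a convex plane curve. The last two results do not involve the diameter of the set. Our estimates do: we have not been able to replace $N^\epsilon$ with $|S|^\epsilon$. Also, the exponent $\rho(Z)$ is optimal for coordinate subspaces, but we make no such claim for curved subvarieties.

\medskip
The proof quotes no decoupling theorem. For $d=1$ it gives a proof of Vinogradov's mean value theorem with no induction on the degree. Its main step is a decoupling modulo a power of a large prime $p$, Theorem \ref{local}, into residue classes and into $p$-adic neighborhoods of hypersurfaces of degree less than $k$. As in the method of Bourgain and Guth \cite{BG}, we look at the pieces that are significant at a given point. We then work on their Zariski closure, whatever its dimension and degree. Section \ref{Trans} proves the required transversality on every such variety at once. The multilinear estimate in Section \ref{Multi} is an entropy form of the ball inflation of \cite{BDG}. Finally, we iterate Theorem \ref{local} with a new prime at each step, so that the neighborhoods of hypersurfaces never have to be rescaled. The iteration stops when certain determinants have too many divisors to be nonzero.

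Several other ideas are borrowed. Broad parts go back to Guth \cite{Gu}, and congruences modulo auxiliary primes to Linnik, Karatsuba and Wooley \cite{Wo}. Leading monomials and divisibility of determinants come from the determinant method \cite{BP}, \cite{HB}, in which Salberger \cite{Sa} uses many primes simultaneously.

\section{Number theoretical consequences}

We begin with an elementary lemma, which is also needed in the proof of Theorem \ref{rel}. Fix a closed set $Z_0$ and a set $S\subset[N]^d\setminus Z_0$. For each closed $Z\supsetneq Z_0$, choose a closed $Z^\flat$ with $Z_0\subset Z^\flat\subsetneq Z$ that maximizes $w(S\cap Z^\flat)$, and put
$$S_Z=(S\cap Z)\setminus Z^\flat.$$

\begin{lemma}\label{select}
(i) For each closed $Z^*\supsetneq Z_0$ we have, pointwise,
$$|f_{S\cap Z^*}|\le4^{n+1}\max_{Z_0\subsetneq Z\subset Z^*}\Br^{Z_0,Z}_{S_Z}.$$
(ii) For each $u\ge1$ we have $\sum_Z w(S_Z)^u\le n\,w(S)^u$, where the sum is over the closed $Z\supsetneq Z_0$ with $\rk Z-\rk Z_0\le u$.
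\end{lemma}
\begin{proof}
(i) Fix a point where $f_{S\cap Z^*}\ne0$. Let $Z$ be minimal among the closed sets between $Z_0$ and $Z^*$ for which
$$|f_{S\cap Z}|\ge4^{\rk Z-\rk Z^*}|f_{S\cap Z^*}|.$$
Then $Z\ne Z_0$, and $|f_{S\cap Z'}|\le\frac14|f_{S\cap Z}|$ for all closed $Z'$ with $Z_0\subset Z'\subsetneq Z$. For such $Z'$, the sum
$$f_{S_Z\setminus Z'}=f_{S\cap Z}-f_{S\cap Z^\flat}-f_{S\cap Z'}+f_{S\cap Z^\flat\cap Z'}$$
has modulus at least $\frac14|f_{S\cap Z}|$.

(ii) Suppose $\rk Z-\rk Z_0=t$. Choose $x_1,\dots,x_t\in S\cap Z$ in turn, with $x_i$ outside the closure of $Z_0\cup\{x_1,\dots,x_{i-1}\}$. At each step the available points have weight at least $w(S_Z)$. The tuple determines $Z$, which is the closure of $Z_0\cup\{x_1,\dots,x_t\}$. Hence the sum of $w(S_Z)^t$ over all such $Z$ is at most $w(S)^t$. Multiply by $w(S)^{u-t}$ and sum over $t$.
\end{proof}

\begin{theorem}\label{ell2}
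For each nonempty $A\subset[N]^d$, each $a:A\to\C$ and each $q\ge2$,
$$\|f_A\|_{L^q(\T)}\lesssim_{\epsilon,q}N^\epsilon\max_Z|A\cap Z|^{\frac12-\frac{\rho(Z)}q}\ \|a\|_{l^2},$$
where the maximum is over the closed sets that meet $A$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{select}(i) with $Z_0=\emptyset$, $S=A$, $Z^*=[N]^d$. Fix one of the $O(1)$ possible values $\rho$ of $\rho(Z)$, and let $q'=\max(q,2\rho)$. Since $\Br_{A_Z}^{\emptyset,Z}\le|A_Z|^{1/2}w(A_Z)^{1/2}$, Theorem \ref{rel} gives
\begin{equation}\label{classes}
\Big\|\max_{\rho(Z)=\rho}\Br_{A_Z}^{\emptyset,Z}\Big\|_q^{q'}\lesssim N^\epsilon\sum_{\rho(Z)=\rho}|A_Z|^{\frac{q'}2-\rho}\,w(A_Z)^{\frac{q'}2}.
\end{equation}
Now use Lemma \ref{select}(ii), noting that $\rk Z\le\rho\le q'/2$. The maximum in the statement is at least $1$, because points are closed.
\end{proof}

For $A=[N]^d$ this is sharp at every $q$. Indeed, if the polynomials of degree less than $k$ that vanish on $Z$ define a variety of dimension $j$, then $|Z|\lesssim N^j$ and $\rho(Z)\ge\rho_j$. The indicator function of a $j$-dimensional face of the cube attains the corresponding bound.

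For $A\subset[N]^d$ and an integer $s\ge1$, let $J_s(A)$ be the number of solutions $x_1,\dots,x_{2s}\in A$ of the system
$$x_1^\gamma+\dots+x_s^\gamma=x_{s+1}^\gamma+\dots+x_{2s}^\gamma,\qquad 1\le|\gamma|\le k,$$
where $\gamma$ is a multi-index. Below, $A_Z$ is defined using $a\equiv1$ and $Z_0=\emptyset$.

\begin{corollary}\label{count}
For each $A\subset[N]^d$ and each $s\ge1$,
$$J_s(A)\lesssim_{\epsilon,s}N^\epsilon\Big(|A|^s+\sum_{Z\ne\emptyset,\ \rho(Z)<s}|A_Z|^{2s-\rho(Z)}\Big).$$
If each hypersurface of degree less than $k$ contains at most $C|A|^{1/2}$ points of $A$, then
\begin{equation}\label{mc}
J_s(A)\lesssim_{\epsilon,s,C}N^\epsilon\big(|A|^s+|A|^{2s-\rho_d}\big).
\end{equation}
\end{corollary}
\begin{proof}
Use \eqref{classes} with $a\equiv1$ and $q=2s$. The classes with $\rho\ge s$ contribute $O(N^\epsilon|A|^s)$. For \eqref{mc}, consider the proper closed sets with $\rk Z=r$ and $\rho(Z)=\rho$, where $r\le\rho<s$. By Lemma \ref{select}(ii) they contribute $\lesssim|A|^r|A|^{(2s-\rho-r)/2}\le|A|^s$.
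\end{proof}

The square $[N]^2$ satisfies the hypothesis of \eqref{mc}, so this inequality contains the two dimensional Parsell--Vinogradov theorem in every degree. In the case $d=k=2$ of \cite{BD}, we get for every $A\subset[N]^2$
$$J_s(A)\lesssim_{\epsilon,s} N^\epsilon\Big(|A|^s+|A|^{2s-4}+\sum_\ell|A\cap\ell|^{2s-3}\Big),$$
with the sum over the lines containing at least two points of $A$. Moreover, if at most $L$ points of $A$ are collinear, then
$$\|f_A\|_8\lesssim_\epsilon N^\epsilon L^{1/8}\|a\|_{l^2}.$$
Squares and arithmetic progressions show that none of these terms can be improved. As an example, let $N$ be prime and let $A$ consist of the points $(x,x^2\bmod N)$, no three of which are collinear. Then $J_4(A)\lesssim N^{4+\epsilon}$. The decoupling in \cite{BD} gives $N^{7+\epsilon}$ for this set, and $l^2$ decoupling in $L^6$ gives $N^{5+\epsilon}$.

\section{A Brascamp--Lieb inequality}

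From now on $p$ is a prime, and logarithms and entropies are taken in base $p$. Let $\beta$ be a random element of a finite abelian group $G$. For a subgroup $H$ define the \emph{deficit}
$$D(H)=\log[G:H]-\mathbf H(\beta+H),$$
where $\mathbf H$ is Shannon entropy. Standard properties of entropy give
\begin{equation}\label{mono}
0\le D(H)-D(H')\le\log[H':H]\qquad\text{if }H\subset H',
\end{equation}
\begin{equation}\label{super}
D(H)+D(H')\le D(H\cap H')+D(H+H').
\end{equation}
Suppose $H\subset H'$, and let $\Psi\ge0$ be an $H$-invariant function on $G$ with $\Psi(\beta)>0$ almost surely. If $\Psi'$ is the average of $\Psi$ over the cosets of $H'$, then
\begin{equation}\label{DV}
\E\log\Psi(\beta)\le\E\log\Psi'(\beta)+D(H)-D(H').
\end{equation}
To see this, let $\nu$ be the law of $\beta$. The left side minus the right side is
$$\E\log\frac{\Psi(\beta)\,\nu(\beta+H')}{[H':H]\,\Psi'(\beta)\,\nu(\beta+H)}.$$
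The fraction has expectation at most $1$, so Jensen's inequality applies.

We need the following abstract Brascamp--Lieb inequality. The proof is the familiar splitting along critical subspaces from \cite{CLL} and \cite{BCCT}. See \cite{CC} for the link with entropy.

\begin{lemma}\label{BL}
Let $W$ be a finite dimensional vector space. Let $\delta$ be a real function on its subspaces that decreases under inclusion, vanishes at $W$ and satisfies \eqref{super}. Suppose that finitely many subspaces $V_i$ and numbers $c_i\ge0$ satisfy
\begin{equation}\label{BLcond}
\sum_ic_i\cd(V+V_i)\le\cd V\qquad\text{for all subspaces }V.
\end{equation}
Then $\sum_ic_i\delta(V_i)\le\delta(0)$.
\end{lemma}
\begin{proof}
We induct on $\dim W$, and discard the $V_i$ equal to $W$. Taking $V=V_i$ shows that $c_i\le1$. Only finitely many distinct inequalities occur in \eqref{BLcond}, so the admissible $(c_i)$ form a compact polytope. It suffices to treat a vertex.

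If \eqref{BLcond} is strict for all $V\ne0,W$, then at most one $c_i$ is nonzero, and the conclusion is clear. Otherwise fix $V\neq0,W$ giving equality. The induction hypothesis for $W/V$ gives
$$\sum c_i\delta(V+V_i)\le\delta(V).$$
If $V'\subset V$, the codimension of $V'+(V\cap V_i)$ in $V$ is $\cd(V'+V_i)-\cd(V+V_i)$. So \eqref{BLcond} holds in the space $V$ for the subspaces $V\cap V_i$, and
$$\sum c_i\big(\delta(V\cap V_i)-\delta(V)\big)\le\delta(0)-\delta(V).$$
Add the two inequalities and use \eqref{super}.
\end{proof}

\section{Transversality}\label{Trans}

\begin{definition}
A \emph{system} over a ring $R$ consists of a direct summand $W$ of $\cP_k(R)$ and of polynomials $P_{j,1},\dots,P_{j,r_j}\in\cP_j(R)$ for $0\le j<k$, such that
$$\cP_{k-j}(R)\,P_{j,l}\subset W,\qquad r_j\le\dim\cP_j(\R),\qquad r_{k-1}\ge1.$$
Its \emph{exponent} is $\rho=r_0+\dots+r_{k-1}$.
\end{definition}

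In this section the system is over a field $F$ of characteristic zero. Let $Y\subset\mathbb A^d_F$ be an irreducible variety of dimension $r$, and let $\Theta$ be a Zariski dense set of $F$-points of $Y$. For a smooth point $y$ define
$$V_j(y)=\{P\in W:\ (P-P(y))|_Y\text{ vanishes at $y$ to order at least }j+1\}.$$
In particular $V_0(y)=W$. Fix $J\ge1$ and a nonempty Zariski open set $Y^\circ$ of smooth points on which the following hold:
\begin{itemize}
\item some fixed $r$ of the coordinate functions are local coordinates;
\item $\dim V_j(y)$ is constant for each $j\le J$;
\item $V_J(y)$ consists of the elements of $W$ that are constant on $Y$.
\end{itemize}
Such a choice is possible, since the last property holds at any given smooth point for large $J$, and it is an open condition. We are free to shrink $Y^\circ$.

\begin{proposition}\label{trans}
Assume that for each $j$ the polynomials $P_{j,1},\dots,P_{j,r_j}$ are linearly independent on $Y$. Then for each $\epsilon>0$ there are $\xi_1,\dots,\xi_m\in\Theta\cap Y^\circ$ such that for every subspace $V\subset W$
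$$\frac1m\sum_{i=1}^m\Big(\rho\cd(V+V_1(\xi_i))+\sum_{j=0}^J\cd(V+V_j(\xi_i))\Big)\le(J+1+\epsilon)\cd V.$$
\end{proposition}
\begin{proof}
Fix $V$, and let $r-e$ be the generic rank of the differentials of its elements on $Y$. We claim that at each $y\in Y^\circ(F)$ where this rank is attained,
\begin{equation}\label{crit}
\sum_{j=0}^J\big(\cd V-\cd(V+V_j(y))\big)\ge\rho\,e\ge\rho\cd(V+V_1(y)).
\end{equation}
The second inequality holds because $W/V_1(y)$ embeds in the cotangent space at $y$.

For the first, choose local parameters $t_1,\dots,t_r$ at $y$. We take $t_{e+1},\dots,t_r$ of the form $P-P(y)$ with $P\in V$, and $t_1,\dots,t_e$ among the linear functions $x_l-y_l$. Since the rank is maximal and the characteristic is zero, the Taylor series of the elements of $V$ involve only $t_{e+1},\dots,t_r$.

The leading exponent of a nonzero power series is its smallest exponent in the graded lexicographic order. A space of power series has as many leading exponents as its dimension. Let $\Gamma$ be the set of leading exponents of the series $P-P(y)$, $P\in W$. Each $\gamma\in\Gamma$ has $1\le|\gamma|\le J$. The elements of $V_j(y)$ produce exactly the $\gamma\in\Gamma$ with $|\gamma|>j$. Those of $V$ produce only exponents with $\gamma_1=\dots=\gamma_e=0$. The $j$th term in \eqref{crit} equals $\dim V_j(y)/(V\cap V_j(y))$, so it is at least
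$$\#\{\gamma\in\Gamma:\ |\gamma|>j,\ \gamma_1+\dots+\gamma_e>0\}.$$
Summing over $j$, the left side of \eqref{crit} is at least $\sum_{i\le e}\sum_{\gamma\in\Gamma}\gamma_i$.

Now let $i\le e$ and $1\le u\le k$. The $r_{k-u}$ polynomials $t_i^uP_{k-u,l}$ lie in $W$, vanish at $y$, and are independent on $Y$. Hence at least $r_{k-u}$ elements of $\Gamma$ have $\gamma_i\ge u$. Summing over $u$ gives $\sum_{\gamma\in\Gamma}\gamma_i\ge\rho$, which proves \eqref{crit}.

It remains to choose the points. Consider the Jacobian matrix of a basis of $W$ in the fixed local coordinates on $Y^\circ$. Its minors and the constant $1$ span a space $\mathcal R$ of regular functions, of finite dimension $m_0$. For each $V$, the points where the generic rank is not attained are zeros of a nonzero element of $\mathcal R$. By density, we can choose $\xi_1,\dots,\xi_m\in\Theta\cap Y^\circ$ in turn so that any $m_0$ of them impose independent conditions on $\mathcal R$. Then for each $V$, inequality \eqref{crit} holds at all but at most $m_0$ of the $\xi_i$. At the remaining points, the $i$th summand in the statement is at most $(J+1+\rho)\cd V$. Take $m\ge\rho m_0/\epsilon$.
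\end{proof}

\section{The geometric argument}

Consider a system over $\Z$ and the set $(\Z/p^B)^d$. For $t\le B$, a \emph{cap of depth $t$} is a residue class modulo $p^t$. A \emph{tube of depth $t$} is a set of the form
$$\Big\{x:\ \sum_lu_lP_{j,l}(x)\equiv0\pmod{p^t}\Big\},$$
where $u\in\Z^{r_j}$ is not divisible by $p$. For $\zeta:(\Z/p^B)^d\to\C$, write $\zeta(E)$ for the sum of $\zeta$ over $E$. To each integer $b$ we attach the much larger integer
$$M=M(b)=b!\,b^4\,3^{b^5}.$$
A cap $\sigma$ of depth $M$ is \emph{large} if $|\zeta(\sigma)|\ge p^{-(d+n+1)M}$.

\begin{theorem}\label{geom}
For each $\epsilon>0$ and $b_0\ge1$ there is $B$ with the following property. Let $p>B$ be prime, fix a system over $\Z$ of exponent $\rho$, and let $\zeta:(\Z/p^B)^d\to\C$ have total sum of modulus at least $1$. Then there is $b\ge b_0$ with $M=M(b)\le B$ for which (I) or (II) holds.

\smallskip
(I) There are a cap $\theta$ of depth at most $b$ and a tube $T$ of depth $M$ with $|\zeta(\theta\cap T)|\ge p^{-b}$.

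\smallskip
(II) There are positive integers $m,J,L\le b$, caps $\theta_1,\dots,\theta_m$ of depth at most $b$ with $|\zeta(\theta_i)|\ge p^{-b}$, and subgroups $p^LW\subset V_{i,j}\subset W$ for $0\le j\le J$, with $V_{i,0}=W$, such that:

(a) $P_{k-1,1}$ has no zero modulo $p^b$ on any $\theta_i$;

(b) the deficits of every random element of $W/p^LW$ satisfy
$$\frac1m\sum_{i=1}^m\Big(\rho D(V_{i,1})-\sum_{j=0}^J\big(D(p^LW)-D(V_{i,j})\big)\Big)\le\epsilon L;$$

(c) for each cap $\tau\subset\theta_i$ of depth $t\in[b,M]$ and each $P\in V_{i,j}$, some $P'\in P+p^LW$ is constant modulo $p^{\min(M,\,(j+1)t-b)}$ on the union of the large caps in $\tau$.
\end{theorem}
\begin{proof}
We argue by compactness. Suppose there is a counterexample for each $B$, and take their ultraproduct along a nonprincipal ultrafilter. We may assume that the rank of $W$ and the $r_j$ do not depend on $B$. Now $p$ is a nonstandard prime, and $\zeta(\theta)$ is a nonstandard complex number for each cap $\theta$ of standard depth. By {\L}o\'s's theorem, it is enough to verify (I) or (II) in the ultraproduct for some standard $b\ge b_0$.

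The ring $\cO=\varprojlim_t{}^*\Z/p^t\,{}^*\Z$, with $t$ standard, is a complete discrete valuation ring with uniformizer $p$. Its fraction field $F$ has characteristic zero. The system induces systems over $\cO$ and $F$, with modules $W_\cO$ and $W_F$. Caps of standard depth are the balls of $\cO^d$.

Call a cap \emph{significant} if $|\zeta(\theta)|\ge p^{-C}$ for some standard $C$. The whole space is significant, and each significant cap contains a significant cap of the next depth. Let $\Theta\subset\cO^d$ be the set of points all of whose caps are significant. By completeness, each significant cap meets $\Theta$. This applies in particular to large caps.

Let $Y$ be an irreducible component of the Zariski closure of $\Theta$. Then $\Theta\cap Y$ is dense in $Y$. Choose $J$ and $Y^\circ$ as in Section \ref{Trans}, with $Y^\circ$ disjoint from the other components. If $\xi\in\Theta\cap Y^\circ$, every sufficiently small cap around $\xi$ is significant and meets $\Theta$ only in points of $Y$.

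\smallskip
Assume first that some nontrivial combination $P=\sum_lu_lP_{j,l}$ vanishes on $Y$. Scale $u$ to be a primitive vector over $\cO$. Take a small cap $\theta$ as above, and take $b$ larger than its depth with $|\zeta(\theta)|\ge2p^{-b}$. Each large cap in $\theta$ meets $Y$, so it lies in the tube $T=\{P\equiv0\bmod p^M\}$. Thus $|\zeta(\theta\setminus T)|\le p^{-M}$, and (I) holds.

\smallskip
Otherwise Proposition \ref{trans} applies. Shrink $Y^\circ$ so that $P_{k-1,1}$ has no zero on it, and let $\xi_1,\dots,\xi_m$ be the points given by the proposition for $\epsilon/(2n)$. For a subspace $V\subset W_F$ put
$$V^L=(V\cap W_\cO)+p^LW_\cO.$$
Modulo $p^L$ this is a finitely generated module, hence an internal subgroup. We will take $V_{i,j}=V_j(\xi_i)^L$.

We claim that (b) holds for some standard $L$. If not, for each $L$ take a random element violating (b), with deficits $D_L$. Let $\delta(V)\in[0,n]$ be an ultralimit, as $L\to\infty$, of the standard parts of $D_L(V^L)/L$. We have $(V\cap V')^L\subset V^L\cap V'^L$. Also, $V^L+V'^L$ has index at most $p^C$ in $(V+V')^L$, with $C$ independent of $L$. So \eqref{mono} and \eqref{super} show that $\delta$ satisfies the hypotheses of Lemma \ref{BL}. That lemma and Proposition \ref{trans} give
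$$\frac1m\sum_i\Big(\rho\,\delta(V_1(\xi_i))-\sum_{j=0}^J\big(\delta(0)-\delta(V_j(\xi_i))\big)\Big)\le\frac\epsilon{2n}\delta(0)\le\frac\epsilon2.$$
By the choice of the $D_L$, the left side is at least $\epsilon$. This proves the claim. Fix such an $L$.

The subspace $V_j(\xi)$ depends continuously on $\xi\in Y^\circ(F)$, and near $\xi_i$ the variety $Y$ is an analytic graph. So we can choose a small cap $\theta_i$ around $\xi_i$ and a standard $C$ with the following properties. The cap is significant and meets $\Theta$ only in $Y^\circ$. The valuation of $P_{k-1,1}$ is constant on it. For $\xi\in Y\cap\theta_i$ and $j\le J$ we have $V_j(\xi)^L=V_{i,j}$. Finally, by Taylor's formula,
$$P'(\xi')-P'(\xi)\in p^{(j+1)t-C}\cO$$
whenever $P'\in V_j(\xi)\cap W_\cO$ and $\xi,\xi'\in Y\cap\theta_i$ are congruent modulo $p^t$.

Take $b$ larger than all the standard constants that have appeared. Only (c) is left to check. If $\tau$ contains a large cap, pick $\xi\in\Theta\cap\tau$, and pick $P'\in V_j(\xi)\cap W_\cO$ congruent to $P$ modulo $p^L$. Each large cap in $\tau$ contains a point $\xi'\in Y$, and $P'$ is constant modulo $p^M$ on that cap. This gives (c).
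\end{proof}

\section{The multilinear estimate}\label{Multi}

Write $G_t=p^{-t}W/W$. If $\beta\in G_M$ and $\sigma$ is a cap of depth $M$, then $e(\beta(\sigma))$ is well defined. Given numbers $c_\sigma$, and a cap $\tau$ of depth at most $M$, put
$$\psi_\tau(\beta)=\sum_{\sigma\subset\tau,\ \sigma\text{ large}}c_\sigma e(\beta(\sigma)).$$
Norms on finite sets are taken with respect to the uniform probability measure.

\begin{proposition}\label{multi}
Assume (a), (b), (c) from Theorem \ref{geom}, with $b$ large enough in terms of $\epsilon$. Let $U\subset G_M$ be a nonempty set on which $|\psi_{\theta_i}|\ge\mu>0$ for all $i$. Then for some $i$ and some $t\in[b^4,M]$,
$$\mu^{2\rho}\frac{|U|}{|G_M|}\le p^{3\epsilon t}\Big(\sum_{\tau\subset\theta_i\text{ of depth }t}\|\psi_\tau\|_{2\rho}^2\Big)^\rho.$$
\end{proposition}
\begin{proof}
Let $\beta$ be uniformly distributed on $U$, and let $D$ denote its deficits in $G_M$. For $0\le u<M/L$ and $p^LW\subset V\subset W$ define
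$$H_u=G_{uL},\qquad H_u(V)=p^{-(u+1)L}V/W,\qquad \Delta_u(V)=D(H_u(V))-D(H_{u+1}).$$
Write $\Delta_u=\Delta_u(p^LW)$. Then
$$0\le\Delta_u(V)\le\Delta_u\le nL,\qquad \sum_u\Delta_u=D(0)=\log\frac{|G_M|}{|U|}.$$
The group $H_{u+1}/H_u$ is isomorphic to $W/p^LW$. Applying (b) conditionally on $\beta+H_{u+1}$ and averaging, we find
\begin{equation}\label{window}
\frac1m\sum_i\Big(\rho\Delta_u(V_{i,1})-\sum_{j=0}^J\big(\Delta_u-\Delta_u(V_{i,j})\big)\Big)\le\epsilon L.
\end{equation}
For a function $\Psi$ on $G_M$, let $\Psi_u$ be its average over the cosets of $H_u$. Put $l_0=b^4$ and $l_1=b^43^{b^5}$. Fix $i$ and an integer $l\in[l_0,l_1]$. Let $t=lL$, and let $\tau$ range over the caps of depth $t$ in $\theta_i$.

\smallskip
\emph{Step 1: orthogonality.} Let $\Psi=|\psi_{\theta_i}|^2$. Call two large caps in $\theta_i$ equivalent if each element of $W$ takes the same value on them modulo $p^{uL}$. By orthogonality, $\Psi_u$ is the sum over the equivalence classes of the squared moduli of the corresponding subsums. The module $W$ contains $P_{k-1,1}$ and its products with the coordinate functions. By (a), each class therefore lies in a cap of depth $uL-b$.

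If $u\ge4b$, then $2(uL-b)-b\ge(u+1)L$. So (c), with $j=1$, shows that $\Psi_u$ is invariant under $H_u(V_{i,1})$. Also $\Psi_l\le p^{db}\sum_\tau|\psi_\tau|^2$, by the Cauchy--Schwarz inequality. We apply \eqref{DV} for each $u<l$, using only $H_u$-invariance when $u<4b$. This yields
\begin{equation}\label{step1}
2\log\mu\le\E\log\sum_\tau|\psi_\tau(\beta)|^2+\sum_{u<l}\Delta_u(V_{i,1})+O(b^2).
\end{equation}

\emph{Step 2: ball inflation.} Let $\Sigma=\sum_\tau\|\psi_\tau\|_{2\rho}^2$, and omit the $\tau$ with $\psi_\tau=0$. H\"older's inequality gives
$$\Big(\sum_\tau|\psi_\tau|^2\Big)^\rho\le\Phi:=\Sigma^{\rho-1}\sum_\tau\|\psi_\tau\|_{2\rho}^{2-2\rho}|\psi_\tau|^{2\rho},$$
and the mean of $\Phi$ over $G_M$ is $\Sigma^\rho$. Put $u'=u+1+b$, and define $j=j(u,l)\ge0$ by
$$jl<u'\le(j+1)l.$$
Suppose $j\le J$ and $P\in V_{i,j}$. Then $(u+1)L\le(j+1)t-b$. By (c), each $|\psi_\tau|$ is invariant under a translation that agrees with $p^{-(u+1)L}P$ modulo $H_u$. Hence $\Phi_u$ is invariant under $H_u(V_{i,j})$. Applying \eqref{DV} for all $u$, with only $H_u$-invariance when $j>J$, we get
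\begin{equation}\label{step2}
\E\log\Phi(\beta)\le\rho\log\Sigma+D(0)-\sum_{j=0}^J\ \sum_{u:\,j(u,l)=j}\big(\Delta_u-\Delta_u(V_{i,j})\big).
\end{equation}
The conditions $u<l$ and $j(u,l)=0$ differ for only $b$ values of $u$. So \eqref{step1} and \eqref{step2} combine to give
\begin{equation}\label{comb}
\log\Big(\mu^{2\rho}\frac{|U|}{|G_M|}\Big)\le\rho\log\Sigma+X_{i,l}+O(b^2),
\end{equation}
where
$$X_{i,l}=\rho\sum_{u:\,j(u,l)=0}\Delta_u(V_{i,1})-\sum_{j=0}^J\ \sum_{u:\,j(u,l)=j}\big(\Delta_u-\Delta_u(V_{i,j})\big).$$

\emph{Step 3: averaging over the depth.} We sum over $l\in[l_0,l_1]$ with the weights $l^{-2}$. These weights make all values of $j$ count equally. Indeed, if $(J+1)l_0\le u'\le l_1$ and $0\le j\le J$, then
$$\sum_{l:\,j(u,l)=j}l^{-2}=\frac1{u'}+O\Big(\frac{b^2}{u'^2}+\frac1{l_1}\Big).$$
For these $u$ we use \eqref{window}. For the other $u$ we drop the negative terms in $X_{i,l}$. The positive terms total $O(b^2)$ for $u'<(J+1)l_0$, and there are none for $u'>l_1$. Altogether,
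$$\sum_{l=l_0}^{l_1}l^{-2}\,\frac1m\sum_iX_{i,l}\le\epsilon L\ln\frac{l_1}{l_0}+O(b^4)\le\sum_{l=l_0}^{l_1}l^{-2}\cdot2\epsilon lL,$$
since $\ln(l_1/l_0)\ge b^5$ and $b$ is large. Thus $X_{i,l}\le2\epsilon t$ for some $i$ and $l$. As $t\ge b^4$, the error term in \eqref{comb} is at most $\epsilon t$.
\end{proof}

\section{Linear versus multilinear decoupling}

For $c:(\Z/p^B)^d\to\C$ and $E\subset(\Z/p^B)^d$ write
$$\phi_E(\beta)=\sum_{x\in E}c_xe(\beta(x)),\qquad\beta\in G_B.$$
We omit the subscript when $E$ is the whole space.

\begin{theorem}\label{local}
For each $0<\eta<1$ there are $B$ and $p_0$ with the following property. Fix a prime $p\ge p_0$, a system over $\Z$ of exponent $\rho$, and a probability measure $\omega$ on $(\Z/p^B)^d$. Assume that $\omega$ gives positive mass to each point. Then there is a finite family of triples $(E,t,\kappa)$, where $1\le t\le B$, $\kappa\ge0$, and $E$ is a nonempty subset of a cap or a tube of depth $t$, such that
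\begin{equation}\label{budget}
\sum\kappa\,p^{-\eta t}\omega(E)^\rho\le p^{-1},
\end{equation}
and such that for every $c$
\begin{equation}\label{dec}
\|\phi\|_{2\rho}^{2\rho}\le\sum\kappa\,\|\phi_E\|_{2\rho}^{2\rho}.
\end{equation}
\end{theorem}
\begin{proof}
Let $\epsilon=\eta/4$ and let $b_0$ be large in terms of $\eta$. Take $B$ from Theorem \ref{geom}, and let $p_0$ be large in terms of $B$. Normalize $\|\phi\|_{2\rho}=1$, so that $|\phi|\le p^{nB}$.

Pigeonhole a dyadic size $\lambda$ of $|\phi|$. At each point $\beta$ with $|\phi(\beta)|\ge\lambda$, apply Theorem \ref{geom} to $\zeta(x)=c_xe(\beta(x))/\lambda$. After pigeonholing again, we have a set $U\subset G_B$ with
\begin{equation}\label{level}
\lambda^{2\rho}|U|/|G_B|\ge p^{-1},
\end{equation}
on which the same alternative holds with the same $b$. For each $b$ and each alternative we construct triples, independent of $c$, that give \eqref{dec} in that case and contribute at most $p^{-2}$ to \eqref{budget}. The union of these at most $2B$ families then proves the theorem.

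\smallskip
\emph{Alternative (I).} Fix a cap $\theta$ of depth at most $b$ and an index $j$ with $r_j\geq 1$. Let $v(x)=(P_{j,l}(x))_l\in(\Z/p^M)^{r_j}$. Consider the subgroups $\Lambda$ contained in the kernel of some linear form $u$ not divisible by $p$. For each of them, the set
$$E_\Lambda=\{x\in\theta:v(x)\in\Lambda\}$$
lies in a tube of depth $M$. If $\Lambda\ne0$, choose a proper subgroup $\Lambda'$ maximizing $\omega(E_{\Lambda'})$, and put $E_\Lambda^*=E_\Lambda\setminus E_{\Lambda'}$. Put $E_0^*=E_0$.

Suppose $\Lambda/p\Lambda$ has dimension $g\ge1$, and note that $g\le r_j\le\rho$. Choose $x_1,\dots,x_g\in E_\Lambda$ in turn, with $v(x_i)$ outside the subgroup generated by $p\Lambda$ and the earlier $v(x_{i'})$. At each step the available points have mass at least $\omega(E^*_\Lambda)$, and the resulting vectors generate $\Lambda$. As in Lemma \ref{select}(ii), it follows that
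$$\sum_\Lambda\omega(E^*_\Lambda)^\rho\le n+1.$$

At a point of $U$ we have $|\phi_{E_{\ker u}}|\ge p^{-b}\lambda$ for some $\theta$, $j$ and $u$. Take a minimal $\Lambda\subset\ker u$ with
$$|\phi_{E_\Lambda}|\ge2^{\log|\Lambda|-nM}p^{-b}\lambda.$$
Then $|\phi_{E^*_\Lambda}|\ge2^{-nM-1}p^{-b}\lambda\ge p^{-b-1}\lambda$. By \eqref{level}, inequality \eqref{dec} holds with the triples $(E^*_\Lambda,M,p^{1+2\rho(b+1)})$, for all $\theta,j,\Lambda$ with $E^*_\Lambda\ne\emptyset$. They contribute at most $p^{O(b)-\eta M}\le p^{-2}$ to \eqref{budget}.

\smallskip
\emph{Alternative (II).} There are at most $p^{O(b^3)}$ choices for $m,J,L$, the $\theta_i$ and the $V_{i,j}$. At this cost in \eqref{level}, we may assume that they are the same at all points of $U$.

Let $\mathcal C$ be a coset of $G_M$ that meets $U$. For caps $\sigma$ of depth $M$, the modulus $|\phi_\sigma|$ is constant on $\mathcal C$. So the large caps are the same throughout $\mathcal C$. Let $\psi_\tau$ be the part of $\phi_\tau$ coming from the large caps. On $\mathcal C$, and at any fixed depth at most $M$,
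$$\sum_\tau|\phi_\tau-\psi_\tau|\le p^{-(n+1)M}\lambda.$$
In particular $|\psi_{\theta_i}|\ge\frac12p^{-b}\lambda$ on $U\cap\mathcal C$. Proposition \ref{multi} gives $t\in[b^4,M]$ with
$$\tfrac12p^{-b}\lambda\Big(\frac{|U\cap\mathcal C|}{|\mathcal C|}\Big)^{\frac1{2\rho}}\le p^{\frac{3\epsilon t}{2\rho}}\Big(\Big(\sum_{\tau}\|\phi_\tau\|^2_{L^{2\rho}(\mathcal C)}\Big)^{\frac12}+p^{-(n+1)M}\lambda\Big),$$
where $\tau$ ranges over all caps of depth $t$. The last term can be absorbed, because $|\mathcal C|\le p^{nM}$. By H\"older's inequality,
$$\lambda^{2\rho}\frac{|U\cap\mathcal C|}{|\mathcal C|}\le p^{O(b)}\sum_{t=b^4}^Mp^{3\epsilon t}\sum_{\tau\text{ of depth }t}\omega(\tau)^{1-\rho}\|\phi_\tau\|_{L^{2\rho}(\mathcal C)}^{2\rho}.$$
Average over $\mathcal C$. We obtain \eqref{dec} with the triples $(\tau,t,p^{Cb^3+3\epsilon t}\omega(\tau)^{1-\rho})$, for $b^4\le t\le M$. Their contribution to \eqref{budget} is at most $\sum_{t\ge b^4}p^{Cb^3-\epsilon t}\le p^{-2}$.
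\end{proof}

\section{The proof of Theorem \ref{rel}}

We induct on $\rho=\rho(Z_1)-\rho(Z_0)\ge1$. Fix $Z_0$ and $Z_1$, and write $\Br_S=\Br_S^{Z_0,Z_1}$. Integrals are over $\T(Z_0)$. Define
$$\cM_S=\max_{Z\text{ closed},\ Z_0\subset Z\subsetneq Z_1}|f_{S\cap Z}|.$$
The induction hypothesis is used only in the next lemma. When $\rho=1$ we have $\cM_S=0$, and the lemma is trivial.

\begin{lemma}\label{transition}
If $S'\subset S\subset Z_1\setminus Z_0$, then $\int\min(\Br_S,\cM_{S'})^{2\rho}\lesssim_\epsilon N^\epsilon w(S)^\rho$.
\end{lemma}
\begin{proof}
For closed $Z$ strictly between $Z_0$ and $Z_1$, put $\rho_Z=\rho(Z)-\rho(Z_0)\in[1,\rho-1]$. We have $\Br_S\le\Br^{Z,Z_1}_{S\setminus Z}$. By Lemma \ref{select}(i),
$$\min(\Br_S,\cM_{S'})^{2\rho}\lesssim\sum_Z\big(\Br_{S'_Z}^{Z_0,Z}\big)^{2\rho_Z}\big(\Br^{Z,Z_1}_{S\setminus Z}\big)^{2(\rho-\rho_Z)}.$$
The first factor is constant on each coset $\alpha+\T(Z)$. On such a coset, the second factor is controlled by the induction hypothesis for $(Z,Z_1)$ with coefficients $a_xe(\alpha(x))$. We then integrate the first factor using the hypothesis for $(Z_0,Z)$. The term indexed by $Z$ thus has integral
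$$\lesssim N^\epsilon w(S'_Z)^{\rho_Z}w(S)^{\rho-\rho_Z}.$$
Since $\rk Z-\rk Z_0\le\rho_Z$, Lemma \ref{select}(ii) allows us to sum over $Z$.
\end{proof}

Let $W$ be the group of polynomials in $\cP_k(\Z)$ that vanish on $Z_0$, and let $r_j=h_{Z_1}(j)-h_{Z_0}(j)$. Choose $P_{j,1},\dots,P_{j,r_j}\in\cP_j(\Z)$ that vanish on $Z_0$ and are linearly independent on $Z_1$. By Cramer's rule we may take their coefficients to be $N^{O(1)}$. This is a system of exponent $\rho$.

Say that $S\subset Z_1\setminus Z_0$ is \emph{$Q$-degenerate} if $Q=Q_*\prod_{j:\,r_j\ge1}Q_j$, where $S$ lies in one residue class modulo $Q_*$, and $Q_j$ divides
$$\det\big(P_{j,l}(x_i)\big)_{1\le i,l\le r_j}\qquad\text{for all }x_1,\dots,x_{r_j}\in S.$$
Let $K(Q)$ be the smallest constant such that
$$\int\Br_S^{2\rho}\le K(Q)\,w(S)^\rho$$
for all coefficients and all $Q$-degenerate $S$. Every set is $1$-degenerate, so we need to bound $K(1)$.

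There is a constant $C_0$ such that
\begin{equation}\label{end}
K(Q)\le1\qquad\text{for }Q>N^{C_0}.
\end{equation}
Indeed, for such $Q$ either $S$ has at most one point, or all the determinants vanish for some $j$. In the second case a nontrivial integer combination of the $P_{j,l}$ vanishes on $S$ and on $Z_0$, but not on all of $Z_1$. Then $\Br_S=0$.

Fix $\eta\in(0,1)$ and take $B,p_0$ from Theorem \ref{local}. We may assume $p_0\ge2\cdot8^{\rho_d}$. Let $Q\le N^{C_0}$, and let $p$ be the least prime $p\ge p_0$ that does not divide $Q$. Chebyshev's estimate gives $p\lesssim_\eta\ln N$. We claim that
\begin{equation}\label{rec}
K(Q)\le\max_{1\le t\le B}p^{\eta t}K(Qp^t)+C_{\epsilon,\eta}N^\epsilon.
\end{equation}

Let $S$ be $Q$-degenerate, with $w(S)=1$. Let $\sigma$ range over the residue classes modulo $p^B$, and identify subsets of $(\Z/p^B)^d$ with their preimages in $\Z^d$. Apply Theorem \ref{local} with
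$$\omega(\sigma)=\tfrac12\big(w(S\cap\sigma)+p^{-dB}\big).$$
For each triple $(E,t,\kappa)$, the set $S\cap E$ is $Qp^t$-degenerate. This is clear if $E$ lies in a cap. If it lies in a tube, the relation defining the tube makes the corresponding determinants divisible by $p^t$. Also, \eqref{budget} implies $\sum\kappa\le p^{O(B)}$.

Put $\cM=\sum_\sigma\cM_{S\cap\sigma}$. This function is constant on the cosets of $G_B\subset\T(Z_0)$, and for every $E$
$$|f_{S\cap E}|\le\Br_{S\cap E}+\cM.$$
Let $\Omega$ be the union of the cosets of $G_B$ on which $\max\Br_S\ge p^{C_1B}\cM$, where $C_1$ is a large constant.

On a coset $\alpha+G_B$, the functions $f_{S\cap E}$ have the form $\phi_E$, with $c_\sigma=f_{S\cap\sigma}(\alpha)$. Since $\Br_S\le|f_S|$, inequality \eqref{dec} gives
$$\|\Br_S\|_{L^{2\rho}(\alpha+G_B)}^{2\rho}\le4^\rho\sum\kappa\Big(\|\Br_{S\cap E}\|_{L^{2\rho}(\alpha+G_B)}^{2\rho}+\cM(\alpha)^{2\rho}\Big).$$
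Recall that $|G_B|\le p^{nB}$. If the coset lies in $\Omega$ and $C_1$ is large, the terms with $\cM$ add up to at most half of the left side. We integrate over $\Omega$, and use $w(S\cap E)\le2\omega(E)$ together with \eqref{budget}, to get
$$\int_\Omega\Br_S^{2\rho}\le2\cdot8^\rho\sum\kappa\,K(Qp^t)\,\omega(E)^\rho\le\max_{1\le t\le B}p^{\eta t}K(Qp^t).$$
Outside $\Omega$ we have
$$\Br_S\le p^{(C_1+d)B}\max_\sigma\min(\Br_S,\cM_{S\cap\sigma}).$$
By Lemma \ref{transition} and $p\lesssim_\eta\ln N$, this region contributes $O_{\epsilon,\eta}(N^\epsilon)$. This proves \eqref{rec}.

Finally, iterate \eqref{rec} starting from $Q=1$. After $O(\ln N)$ steps we reach a modulus $Q$ with $N^{C_0}<Q\lesssim_\eta N^{C_0}(\ln N)^B$, where \eqref{end} applies. The factors $p^{\eta t}$ collected on the way multiply to $Q^\eta$. Therefore
$$K(1)\lesssim_{\epsilon,\eta}N^{\epsilon+C_0\eta}(\ln N)^{B+1}.$$
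Since $\epsilon$ and $\eta$ are arbitrary, this closes the induction and proves Theorem \ref{rel}. \qed

\end{document}
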